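\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\lap}{\lessapprox}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Beyond triply well-factorable weights]{Primes in arithmetic progressions to large moduli, beyond triply well-factorable weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the primes retain level of distribution $5/8$ when absolute values are taken over a factor of the modulus as large as $x^{1/3-\eps}$. Moreover, triple well-factorability is not needed for this level: one well-factorable factor of level $x^{1/6}$ suffices. This strengthens theorems of Lichtman and Pascadi. For arbitrary well-factorable weights we obtain level $39/67\approx0.582$, improving the level $4/7\approx0.571$ of Bombieri--Friedlander--Iwaniec. The main input is a Type II estimate that reaches balanced convolutions, which we derive from a large sieve inequality for integer matrices.
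\end{abstract}

\maketitle

\section{Introduction}

Write $\pi(x;q,a)$ for the number of primes $p\le x$ with $p\equiv a\pmod q$. Put
\[
E(x;q,a)=\pi(x;q,a)-\frac{\pi(x)}{\varphi(q)}
\]
if $(a,q)=1$, and $E(x;q,a)=0$ otherwise. The Bombieri--Vinogradov theorem bounds $\sum_{q\le x^\vartheta}|E(x;q,a)|$ by $O(x(\log x)^{-A})$ when $\vartheta<\frac12$, and Elliott and Halberstam predicted the same for every $\vartheta<1$. Sieve methods can work with weights in place of absolute values, and levels $\vartheta$ well above $\frac12$ are known when the weights factor.

\begin{definition}
A sequence has \textbf{level $Q$} if it is supported on $[1,Q]$. It is \textbf{well-factorable of level $Q$} if, whenever $Q=Q_1Q_2$ with $Q_i\ge1$, it is the Dirichlet convolution of $1$-bounded sequences of levels $Q_1$ and $Q_2$. It is \textbf{triply well-factorable of level $Q$} if the same holds with three factors.
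\end{definition}

Both properties persist when $Q$ is increased. We prove two theorems.

\begin{theorem}\label{thm:main}
For every small $\eps>0$ there is $\eta>0$ with the following property. Let $A>0$, $0<|a|\le x^\eta$ and $1\le R\le x^{1/3-\eps}$. Suppose that one of the following holds:
\begin{itemize}
\item[(i)] $\lambda$ is triply well-factorable of level $x^{5/8-\eps}/R$;
\item[(ii)] $\lambda$ is the convolution of a well-factorable sequence of level $x^{1/2-\eps}/R$ and an arbitrary $1$-bounded sequence of level $x^{1/8-\eps}$;
\item[(iii)] $\lambda$ is well-factorable of level $x^{25/43-\eps}/R$.
\end{itemize}
Then
\begin{equation}\label{eq:main}
\sum_{r\le R}\Big|\sum_q\lambda_qE(x;qr,a)\Big|\ll_{A,\eps}\frac{x}{(\log x)^A}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:wf}
For every small $\eps>0$ there is $\eta>0$ such that, if $A>0$, $0<|a|\le x^\eta$ and $\lambda$ is well-factorable of level $x^{39/67-\eps}$, then
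\[
\sum_q\lambda_qE(x;q,a)\ll_{A,\eps}\frac{x}{(\log x)^A}.
\]
\end{theorem}

The table compares these with earlier results.

\begin{center}
\begin{tabular}{l|l|l}
Source & Weights & Level\\ \hline
Bombieri--Friedlander--Iwaniec \cite{BFI} & well-factorable & $4/7\approx0.571$\\
Theorem \ref{thm:wf} & well-factorable & $39/67\approx0.582$\\ \hline
Maynard \cite{May} & triply well-factorable & $3/5$\\
Lichtman \cite{Li} & triply well-factorable & $66/107\approx0.617$\\
Pascadi \cite{Pa} & triply well-factorable & $5/8$\\
Theorem \ref{thm:main} & (i) or (ii), with $R\le x^{1/3-\eps}$ & $5/8$
\end{tabular}
\end{center}

\subsection{Factorable weights and large moduli}
Lichtman \cite{Li} reached level $\frac58$ under Selberg's eigenvalue conjecture, and Pascadi \cite{Pa} removed that assumption. For fixed $a$, Pascadi's theorem is the case $R=1$ of (i). His Type II estimate \cite[Proposition 4.4]{Pa} also gives (i) for $R\le x^{1/4-\eps}$. At level $\frac58$ it requires the shorter variable to be at most $x^{3/8}$, and for larger $R$ it misses products of four factors near $x^{1/4}$. Our Type II estimate allows the shorter variable to reach $x^{1/2}$. As a result, more than half of the modulus, on the logarithmic scale, may lie outside the absolute values.

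Taking $R=x^{1/3-\eps}$ in (ii) shows how little factorability the level $\frac58$ requires.

\begin{corollary}
Let $\gamma,\sigma$ be arbitrary $1$-bounded sequences of levels $x^{1/3-\eps}$ and $x^{1/8-\eps}$, and let $\lambda$ be well-factorable of level $x^{1/6}$. Then, for $a$ as in Theorem \ref{thm:main},
\[
\sum_{q,r,s}\lambda_q\gamma_r\sigma_sE(x;qrs,a)\ll_{A,\eps}\frac{x}{(\log x)^A}.
\]
\end{corollary}

Theorem \ref{thm:wf} and case (iii) apply to Iwaniec's weights for both the upper and the lower bound linear sieve. For the upper bound weights alone, with $R=1$, Pascadi \cite{Pa} has the higher level $\frac35$. Sums like \eqref{eq:main} arise in weighted sieves, where they were studied by Fouvry and Grupp \cite{FG}. Yang \cite{Ya} treats related sums for products of a prime and an integer.

We do not go beyond level $\frac58$, and we do not reach $\frac58$ for all well-factorable weights. We also do not treat the large residues $|a|<x^{1+\eps}$ in the second half of the main theorem of \cite{Li}.

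\subsection{Exceptional eigenvalues}
The papers \cite{BFI,May,Li,Pa} use bounds for sums of Kloosterman sums that go back to Deshouillers and Iwaniec \cite{DI}. We use a large sieve inequality for integer matrices. Exceptional eigenvalues affect the size of its saving, but not its range.

Call an integer matrix $g=\mat{u_1}{u_2}{v_1}{v_2}$ \emph{admissible} if $\det g>0$ and both columns are primitive. Then $\mathrm{SL}_2(\Z)g$ contains a unique matrix $\mat1\rho0b$ with $0\le\rho<b$, and $(\rho,b)=1$. We call this matrix the \emph{class} of $g$. Given integers $1\le J\le J'$ and sequences $\lambda_1,\lambda_2$, put
\begin{equation}\label{eq:Phi}
\theta=\frac{\1_{[1,J]}}{J}-\frac{\1_{[1,J']}}{J'},\qquad
\Phi_s(g)=\sum_j\theta(j)\sum_{\ell_1\mid v_1+sju_1}\lambda_1(\ell_1)\sum_{\ell_2:\ s\ell_2\mid v_2+sju_2}\lambda_2(\ell_2).
\end{equation}

\begin{theorem}\label{thm:LS}
Let $B,H,J,J',L_1,L_2,S,U_1,U_2,y\in[1,x^{O(1)}]$. Let $\lambda_i$ have level $L_i$ and satisfy $|\lambda_i|\le x^{o(1)}$. Let $\mathcal H$ be a set of at most $H$ classes with $B\le b<2B$. Let $\mathcal G$ be the set of admissible matrices with class in $\mathcal H$ such that $|u_i|\le U_i$ and $|v_i|\le yU_i$. Put $L=L_1L_2$, $W=U_2/U_1$, $X=yU_1U_2/B$, and
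\[
X_1=y+SL+\frac{SL^2}{J},\qquad X_2=B+W+\frac1W+\frac{SL^2+BWL_1^2+BW^{-1}SL_2^2}{H}.
\]
If $X_1X_2\le X$, then
\[
\sum_{s\le S}\sum_{g\in\mathcal G}|\Phi_s(g)|^2\le x^{o(1)}HX\Big(\frac1J+\Big(\frac{X_1X_2}{X}\Big)^{1/3}\Big).
\]
\end{theorem}

The idea of replacing Kloosterman sums by the automorphic kernel, and of bounding the kernel on average over the level by elementary counting, is due to Grimmelt and Merikoski \cite{GM1,GM2}. The use of upper bounds for lattice point counts to control the exceptional spectrum goes back to Sarnak and Xue \cite{SX}.

\section{Outline of the proof}

\subsection*{Proof of Theorem \ref{thm:main}}
Vaughan's identity leads to sums over the solutions of $mn-qd=a$ with $n\asymp N\in[x^{1/3},x^{1/2}]$. Here $q<N$ is part of the modulus, and the rest of the modulus, of size $T$, divides $d$. The weight on $q$ may be arbitrary, so we place $r$ inside $q$. As in \cite{BFI}, Cauchy--Schwarz in $(m,q)$ leads to
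\[
nd'-n'd=af,\qquad n'=n+fq.
\]
At level $\frac58$, a second application of Cauchy--Schwarz must keep divisors of total size $L\approx x^{1/4}$ inside the square. In \cite{May,Li,Pa} these divide only one of $d,d'$, which forces $T\ge x^{1/4}$. We keep a divisor of each, so $T\ge x^{1/8}$ is enough.

\subsection*{Proof of Theorem \ref{thm:wf}}
Divisors outside the square are usually merged with $n$ and $n'$, at the cost of forgetting that $f\mid n'-n$. One may instead keep such a divisor in the level of the congruence subgroup, and then this condition survives. To choose between the two options we need to know how a well-factorable weight can be split. We learn this from unique factorization of Dirichlet polynomials.

\subsection*{Proof of Theorem \ref{thm:LS}}
We majorize $\mathcal G$ by a walk of three steps in the hyperbolic plane. By the divisor bound, the first and last steps are spread out on most congruence covers. The spectral gap, applied to the middle step, then gives a saving.

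\section*{Notation}
We write $A\lap B$ for $|A|\le x^{o(1)}B$, and $n\sim N$ for $N\le n<2N$. A sequence is \emph{divisor-bounded} if its $n$th term is $\ll(\tau(n)\log x)^{O(1)}$. All levels are $x^{O(1)}$. The number $\eta>0$ is sufficiently small in terms of $\eps$, and $0<|a|\le x^\eta$. In Sections \ref{sec:level}--\ref{sec:fact}, all weights on moduli are supported on integers coprime to $a$. Imposing this restriction preserves every convolution identity.

The Ramanujan sums satisfy $|c_k(t)|\le(k,t)$, and
\begin{equation}\label{eq:gcd}
\sum_{k>Z}\frac{(k,t)}{k^2}\lap\frac1Z\qquad(Z>0,\ 0<|t|\le x^{O(1)}).
\end{equation}
For a weight $\omega$ put $\widehat\omega(k)=\sum_{k\mid q}\omega_q/q$ and
\[
Y_\omega(t)=\sum_{q\mid t}\omega_q=\sum_k\widehat\omega(k)c_k(t)=Y_\omega^\sharp(t)+Y_\omega^\flat(t),
\]
where $Y^\sharp_\omega$ collects the terms with $k\le D:=x^\eta$. Removing these terms plays the role of the removal of small conductors in Drappeau's work \cite{Dr}. Suppose that $\omega$ is divisor-bounded. Then so is $k\widehat\omega(k)$, and all three functions are $\lap1$ for $0<|t|\le x^{O(1)}$. Also $Y^\sharp_\omega=Y_{\omega^\sharp}$, where $\omega^\sharp_\ell=\ell\sum_{k\le D,\,\ell\mid k}\mu(k/\ell)\widehat\omega(k)$ is divisor-bounded and has level $D$.

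\section{Level of distribution for primes}\label{sec:level}

Here we deduce both theorems from three propositions. In all three, $MN=x$, the sequences are divisor-bounded, and $\alpha_m,\beta_n$ are supported on $m\asymp M$ and $n\asymp N$.

\begin{proposition}[Type II estimate]\label{prop:II}
Let $N\le x^{1/2}$ and $\omega=\gamma*\xi$, where $\gamma$ has level $Q_1$ with $1\le Q_1\le Nx^{-\eps}$. Suppose that $\xi=\sigma_1*\lambda_1=\sigma_2*\lambda_2$, where $\sigma_i,\lambda_i$ have levels $S_i,L_i\ge1$ and $S_1L_1=S_2L_2=T$. Put $L=L_1L_2$, and assume one of the following:
\begin{itemize}
\item[(A)] $N^2S_1S_2\le x^{1-\eps}$ and $N^2T^2L^3\le x^{2-\eps}$;
\item[(B)] $S_1=1$, $NQ_1S_2\le x^{1-\eps}$ and $Q_1^2S_2^3L^4\le x^{2-\eps}$.
\end{itemize}
Then
\begin{equation}\label{eq:II}
\sum_{m,n}\alpha_m\beta_nY^\flat_\omega(mn-a)\lap x^{1-\eta/2}.
\end{equation}
\end{proposition}

The next estimate is of the same kind as \cite[Theorem 5]{BFI}; see also \cite{Ya}.

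\begin{proposition}[Type I estimate]\label{prop:I}
Let $\omega=\sigma*\lambda_1$, with factors of levels $S,L\ge1$ and $S\le Nx^{-\eps}$. Suppose that $L=1$ or that $L^4(M/N+N/M)\le x^{1-\eps}$. Then, for any intervals $I_m$ of integers $n\asymp N$,
\[
\sum_{m\asymp M}\Big|\sum_{n\in I_m}Y_\omega^\flat(mn-a)\Big|\lap x^{1-\eta}.
\]
\end{proposition}

Call $\nu$ \emph{good} for $\omega$ if, with $N=x^\nu$, the left side of \eqref{eq:II} is $\ll x^{1-c}$ for all $\alpha,\beta$. Here $c>0$ depends only on $\eps$ and $\eta$. If $\nu$ is good then so is $1-\nu$.

\begin{proposition}[Ranges for well-factorable weights]\label{prop:ranges}
\leavevmode
\begin{itemize}
\item[(a)] Let $R,\lambda$ be as in Theorem \ref{thm:main}(iii), and let $\gamma$ have level $R$. Then every $\nu\in[\frac13,\frac12]$ is good for $\gamma*\lambda$.
\item[(b)] Let $\lambda$ be as in Theorem \ref{thm:wf}. Then either every $\nu\in[\frac13,\frac12]$ is good for $\lambda$, or $\nu$ is good for $\lambda$ whenever $201\nu$ lies in
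\[
\mathcal E=[30,33]\cup[61,87]\cup[89,112]\cup[114,140].
\]
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Remove the absolute values with coefficients $|\gamma_r|\le1$, and put $\omega=\gamma*\lambda$. Primes below $x^{1-\eps/2}$ and higher prime powers contribute negligibly. By dyadic subdivision and partial summation, and after halving $\eps$ and adjusting $\eta$, it suffices to show that
\[
\sum_{x<n\le x'}\Lambda(n)Y_\omega(n-a)=(x'-x)\sum_q\frac{\omega_q}{\varphi(q)}+O\Big(\frac{x}{(\log x)^A}\Big)\qquad(x\le x'\le2x).
\]
By the Bombieri--Vinogradov theorem, $Y^\sharp_\omega$ contributes an acceptable error plus $x'-x$ times
\[
\sum_\ell\frac{\omega^\sharp_\ell}{\varphi(\ell)}=\sum_{k\le D}\widehat\omega(k)\frac{\mu^2(k)}{\varphi(k)}=\sum_q\frac{\omega_q}{\varphi(q)}+O(x^{-\eta+o(1)}).
\]
So we only need a power saving in
\begin{equation}\label{eq:flat}
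\sum_{x<n\le x'}\Lambda(n)Y^\flat_\omega(n-a).
\end{equation}

Apply Vaughan's identity \cite[\S13.4]{IK} with both parameters equal to $x^{1/3}$. The Type I sums with $M\ll x^{1/3}$ are covered by Proposition \ref{prop:I} with $L=1$. In the other sums both variables are $\gg x^{1/3}$, and Perron's formula removes the condition $x<mn\le x'$. It therefore suffices that every $\nu\in[\frac13,\frac12]$ be good. In case (iii) this is Proposition \ref{prop:ranges}(a).

In cases (i) and (ii), let $N=x^\nu$ and put
\[
Q_1=\min(Nx^{-\eps/2},x^{1/2-\eps}),\qquad S=x^{1/2-\eps}/Q_1.
\]
Since $Q_1\ge R$, the weight $\omega$ is a convolution of three sequences of levels $Q_1,S,x^{1/8}$. Take $S_1=S_2=S$ and $L_1=L_2=x^{1/8}$. If $N\le x^{1/2-\eps/2}$, then $N^2S^2=x^{1-\eps}$ and $N^2T^2L^3=x^{2-\eps}$, which gives (A). Otherwise $S=1$, $NQ_1\le x^{1-\eps}$ and $Q_1^2L^4=x^{2-2\eps}$, which gives (B). So Proposition \ref{prop:II} applies with $\eps/2$.
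\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wf}]
We must bound \eqref{eq:flat} with $\omega=\lambda$. By the preceding proof, we may assume the second alternative in Proposition \ref{prop:ranges}(b).

Heath-Brown's identity \cite[\S13.3]{IK} expresses $\Lambda$ through convolutions of at most eight factors, each equal to $1$, $\log$, or $\mu\1_{[1,(2x)^{1/4}]}$. Localize the variables to sizes $\asymp x^{e_i/201}$, where $e_i\ge0$ and $\sum e_i=201$. We are done if a subsum of the $e_i$ lies in $\mathcal E$.

If some $e_i\ge84$, its variable has coefficient $1$ or $\log$. We apply Proposition \ref{prop:I} to this variable, with $S=Nx^{-\eps}$. We may take $L=1$ if $e_i\ge117$, and $L=x^{(117-e_i)/201}$ otherwise. The latter is permitted because $4(117-e_i)+|201-2e_i|\le165$.

It remains to rule out the case where all $e_i<61$ and no subsum lies in $\mathcal E$. Some partial sum lies in $[61,140]$. So the $e_i$ split into collections $\mathcal A$ and $\mathcal B$ with sums in $(87,89)$ and $(112,114)$. By moving terms from one collection to the other, we see that $\mathcal B$ has no subsum in $[2,23]\cup[27,51]$, and $\mathcal A$ has none in $[2,26]$. In particular, in each collection the terms below $2$ have total below $2$.

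Three terms in $(23,27)$ would have their sum in $\mathcal E$. Hence $\mathcal B$ contains a term $e\in(51,61)$, and its other terms have sum $e'\in(51,63)$. Also $\mathcal A$ contains at least two terms above $26$, and so a term $u\in(26,44.5)$. Both $e+u$ and $e'+u$ lie in $(77,108)\setminus\mathcal E=(87,89)$. Since $e+e'\in(112,114)$, this gives $u\in(30,33)\subset\mathcal E$, a contradiction.
\end{proof}

\section{Preliminary lemmas for the dispersion method}

\begin{lemma}[Moduli below $x^{1/2}$]\label{lem:small}
If $M,N\ge x^\eps$, then
\[
\sum_{\substack{D<k\le x^{1/2-\eta}\\(k,a)=1}}\frac1k\Big|\sum_{m,n}\alpha_m\beta_nc_k(mn-a)\Big|\lap x^{1-\eta/2}.
\]
\end{lemma}

\begin{proof}
For $(k,a)=1$, a check at prime powers gives
\[
c_k(t-a)=\sum_{\substack{k=k_1k_2\\(k_1,k_2)=1}}\frac{\mu(k_1)c_{k_1}(t)}{\varphi(k_1)}\cdot\frac{k_2}{\varphi(k_2)}\sideset{}{^*}\sum_{\chi\bmod k_2}\chi(t)\overline\chi(a).
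\]
The last sum is over primitive characters, and has modulus at most $(k_2,t-a)$. By \eqref{eq:gcd}, the terms with $k_1>D^{1/2}$ contribute $\lap xD^{-1/2}$.

In the other terms, $k_2\sim K$ with $D^{1/2}\ll K\le x^{1/2-\eta}$. Fix $k_1$, $(m,k_1)$ and $(n,k_1)$. This fixes $c_{k_1}(mn)/\varphi(k_1)$, which is at most $1$ in modulus. The multiplicative large sieve bounds the contribution by
\[
\lap K^{-1}(K^2+M)^{1/2}(K^2+N)^{1/2}x^{1/2}\ll x^{1-\eta/2}.\qedhere
\]
\end{proof}

Now let $(q,an)=1$ and $n'=n+fq$ with $n,n'\asymp N$. For $m\equiv a\overline n\pmod q$ put
\begin{equation}\label{eq:dd}
d=\frac{mn-a}{q},\qquad d'=\frac{mn'-a}{q}=d+fm,\qquad\text{so that}\quad nd'-n'd=af.
\end{equation}
We write $\langle\cdot\rangle$ for the mean of a periodic function of $m$ on this progression.

\begin{lemma}[The mean value]\label{lem:mean}
If $f\ne0$ and $\xi$ is divisor-bounded, then $\langle Y^\flat_\xi(d)\overline{Y^\flat_\xi(d')}\rangle\lap1/D$.
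\end{lemma}

\begin{proof}
Consider $\langle c_k(d)c_{k'}(d')\rangle$ with $(kk',a)=1$. Write $k=k_1k_2$ with $k_1\mid n^\infty$ and $(k_2,n)=1$. No prime factor of $k_1$ divides $d$, so $c_{k_1}(d)=\mu(k_1)$ and we may assume $k_1\mid n$. Write $k'=k_1'k_2'$ in the same way with respect to $n'$.

Along the progression, $(d,d')$ moves in steps of $(n,n')$. So $\langle c_{k_2}(d)c_{k_2'}(d')\rangle$ vanishes unless $k_2=k_2'$, in which case it equals $c_{k_2}(nd'-n'd)=c_{k_2}(af)$. By \eqref{eq:gcd}, the required mean is
\[
\lap\sum_{k_1\mid n}\sum_{k_1'\mid n'}\frac1{k_1k_1'}\sum_{k_2>D/k_1}\frac{(k_2,af)}{k_2^2}\lap\frac1D.\qedhere
\]
\end{proof}

\section{Dispersion estimates}

In this section we prove Propositions \ref{prop:II} and \ref{prop:I}, assuming Theorem \ref{thm:LS}. We write $\preceq$ and $\approx$ for inequality and equality up to a factor $x^{O(\eta)}$, with an absolute constant in the exponent. We always take $J'=\lfloor x^2\rfloor$.

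\begin{proof}[Proof of Proposition \ref{prop:II}]
We may assume that $\gamma$ is supported on $q\sim Q$ with $Q\le Q_1$. If $2QT\le x^{1/2-\eta}$, then Lemma \ref{lem:small} gives the result. Otherwise $F:=N/Q$ satisfies
\begin{equation}\label{eq:F}
x^\eps\le F\preceq NT/x^{1/2}.
\end{equation}

\emph{Step 1: Cauchy--Schwarz.} If a fraction has reduced denominator $k$, then $q$ times it has reduced denominator $k/(k,q)$. Expanding in additive characters therefore gives
\[
\1_{q\mid t}\,Y^\flat_\xi(t/q)=\sum_r\frac{\xi_r}{qr}\sum_{\substack{k\mid qr\\k/(k,q)>D}}c_k(t).
\]
So $Y^\flat_\omega(t)$ differs from $\sum_{q\mid t}\gamma_qY^\flat_\xi(t/q)$ by a combination of the $c_k(t)$ with $D<k\le2QD$, with coefficients $\lap1/k$. Lemma \ref{lem:small} handles this difference.

Let $\psi\ge0$ be smooth and compactly supported in $(0,\infty)$, with $\psi(m/M)\ge1$ on the support of $\alpha$. We apply Cauchy--Schwarz in $(m,q)$. Since $MQ\cdot xF=x^2$, it suffices to show, in the notation \eqref{eq:dd}, that
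\begin{equation}\label{eq:goal}
\sum_{\substack{q\sim Q,\ n,n'\asymp N\\(q,an)=1,\ q\mid n'-n}}\Big|\sum_{m\equiv a\overline n\ (q)}\psi\Big(\frac mM\Big)Y^\flat_\xi(d)\overline{Y^\flat_\xi(d')}\Big|\lap x^{1-\eta}F.
\end{equation}
Here $f\ll F$, and for each $f$ there are $\lap x$ triples $(m,n,q)$. So we may discard all $f$ with $|f|<Fx^{-\eta}$.

\emph{Step 2: centring.} By Lemma \ref{lem:mean} we may subtract from $Y^\flat_\xi(d)\overline{Y^\flat_\xi(d')}$ its mean. We then expand $Y^\flat_\xi=Y_\xi-Y_{\xi^\sharp}$. After renaming, each of the four terms has the form
\[
Y_{\sigma_1*\lambda_1}(d)Y_{\sigma_2*\lambda_2}(d')-\langle Y_{\sigma_1*\lambda_1}(d)Y_{\sigma_2*\lambda_2}(d')\rangle,
\]
where $\sigma_i$ has level $S_i$ and $\lambda_i$ has level $L_ix^\eta$. For the factor $\xi^\sharp$, take $\sigma_i$ supported at $1$.

Now write $Y_{\sigma*\lambda}(d)=\sum_{s\mid d}\sigma(s)Y_\lambda(d/s)$, and restrict to $s_i\sim S_i'$ with $S_i'\le S_i$. The conditions $s_1\mid d$ and $s_2\mid d'$ are either inconsistent or confine $m$ to one class modulo $q[s_1,s_2]$. Under either hypothesis,
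\[
y_0:=\frac{M}{QS_1'S_2'}=\frac{xF}{N^2S_1'S_2'}\ge x^\eps.
\]
By Poisson summation, this class carries the proportion $1/[s_1,s_2]$ of $\sum_m\psi(m/M)$, up to a negligible error. We are left with the sums of $\psi(m/M)(G(m)-\overline G)$ over such classes, where $G(m)=Y_{\lambda_1}(d/s_1)Y_{\lambda_2}(d'/s_2)$ and $\overline G$ is its mean on the class. In total there are $\lap xF$ tuples $(m,n,q,f,s_1,s_2)$.

\emph{Step 3: shifting.} Let $J=\lfloor y_0x^{-\eta}\rfloor$ and $s_0=(s_1,s_2)$. Replacing $m$ by $m+jq[s_1,s_2]$ with $1\le j\le J$ changes $\psi(m/M)$ by $O(x^{-\eta})$. So we may replace $G(m)$ by its average over these shifts. Also $\overline G$ is the average over $1\le j\le J'$, up to $O(1/x)$. Thus \eqref{eq:goal} follows if $\sum|\Psi|\lap x^{1-\eta}F$, where the sum is over all tuples and
\[
\Psi=\sum_j\theta(j)\,Y_{\lambda_1}\Big(\frac d{s_1}+j\frac{ns_2}{s_0}\Big)Y_{\lambda_2}\Big(\frac{d'}{s_2}+j\frac{n's_1}{s_0}\Big)\lap1.
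\]
The sum of $\theta$ over any residue class is $O(1/J)$, so $\Psi\lap Lx^{2\eta}/J$. We may therefore assume that $y_0\approx J\preceq L$.

In each case we shall split the tuples into $x^{O(\eta)}$ groups. On each group we write $\Psi=\Phi_s(g)$, where each pair $(s,g)$ arises $\lap1$ times. By Cauchy--Schwarz, it then suffices to prove that
\begin{equation}\label{eq:goal2}
\sum_{s}\sum_{g}|\Phi_s(g)|^2\preceq x^{1-\eps/3}F.
\end{equation}

\emph{Step 4: case (A).} Since $(d,d')\mid af$, tuples with $(d,d')>x^{2\eta}$ have $(d,f)>x^\eta$. There are $\lap x^{1-\eta}F$ of these, and we discard them. For the others, $\Psi$ is the value of $\Phi_1$ at the matrix
\[
\begin{pmatrix}ns_2/s_0&n's_1/s_0\\d/s_1&d'/s_2\end{pmatrix},
\]
which has determinant $af/s_0$. This matrix and $s_0$ determine the tuple up to $x^{o(1)}$ choices. Both $s_0$ and the gcd of each column divide $a\cdot(d,d')$, so we may fix these three numbers.

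Divide each column by its gcd, and negate the first column if necessary. This gives an admissible matrix $g$. The form of $\Phi_1$ is preserved, because $Y_\lambda(ct)=Y_{\lambda'}(t)$ for a sequence $\lambda'\lap1$ of the same level as $\lambda$. We fix a dyadic range $\det g\sim B$, and use Theorem \ref{thm:LS} with all classes in this range. The parameters are
\[
S=1,\quad B\approx F,\quad H\approx F^2,\quad U_1\asymp NS_2',\quad U_2\asymp NS_1',\quad y=y_0,\quad X\approx x.
\]

Put $K=N^2T^2/x$. By (A) and \eqref{eq:F} we have $F^2\preceq K\le Lx^{-\eps}$ and $KL^3\le x^{1-\eps}$. Since $S_i'L_i\le T$ and $W\asymp S_1'/S_2'$,
\[
\frac1y\le\frac{K}{FL}\le\frac{x^{-\eps}}F,\qquad\frac Wy\ll\frac{K}{FL_1^2},\qquad\frac1{Wy}\ll\frac{K}{FL_2^2}.
\]
As $y\approx J\preceq L$, we have $X_1\preceq L^2/y$. Using $F^2\preceq L$, we obtain
\[
X_1X_2\preceq\frac{L^2}{y}\Big(F+W+\frac1W+\frac{L^2}{F^2}+\frac{WL_1^2+W^{-1}L_2^2}{F}\Big)\preceq\frac{KL^3}{F^3}\le\frac{x^{1-\eps}}{F^3}.
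\]
So Theorem \ref{thm:LS} gives a bound $\preceq xF^2\cdot x^{-\eps/3}/F$, which is \eqref{eq:goal2}.

\emph{Step 5: case (B).} Now $s_1=1$, and $\Psi$ is the value of $\Phi_{s_2}$ at
\[
\begin{pmatrix}n&n'\\d&d'\end{pmatrix}=\begin{pmatrix}n&q\\d&m\end{pmatrix}\begin{pmatrix}1&1\\0&f\end{pmatrix}.
\]
The column gcds divide $a$, so they are coprime to all the moduli. We fix them and pass to an admissible matrix as before, without changing $\Phi_{s_2}$. The first factor on the right has determinant $a$, so it lies in one of at most $a^2$ orbits under left multiplication by $\mathrm{SL}_2(\Z)$. Hence each $f$ produces at most $a^2$ classes. The parameters are now
\[
S=2S_2',\quad B\approx H\approx F,\quad U_1=U_2\asymp N,\quad y=M/Q\approx SJ,\quad X\approx x.
\]

Since $J\preceq L$, we have $X_1\preceq SL^2/J\preceq S_2^2L^2/y$. By \eqref{eq:F}, $F\preceq T=L_1=S_2L_2$, and so
\[
X_2\preceq F+\frac{S_2L^2}{F}+L_1^2+S_2L_2^2\preceq\frac{S_2L^2}{F}.
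\]
As $yF=x/Q^2$, we get $X_1X_2/X\preceq Q^2S_2^3L^4/x^2\le x^{-\eps}$. Also $1/J\preceq x^{-\eps}$. Theorem \ref{thm:LS} again gives \eqref{eq:goal2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:I}]
The mean over $n$ of $Y^\flat_\omega(mn-a)$ is $\sum_{k\mid m,\,k>D}\mu(k)\widehat\omega(k)\lap1/D$. So it suffices to treat $Y_\omega$ and $Y_{\omega^\sharp}$ separately, each with its mean subtracted. A weight of level $Q$ then contributes $\lap MQ$. This settles $\omega^\sharp$, and also $\omega$ when $L=1$.

In the remaining case, write $mn-a=sd$ with $s\sim S'$ and $S'\le S$. Put $y=N/S'$ and $J=\lfloor yx^{-\eta}\rfloor$. For fixed $(m,s)$, the variable $n$ lies in at most one class modulo $s$. Passing to the mean on this class, and averaging over the shifts $n\mapsto n+js$ with $1\le j\le J$, costs $\lap MS'J\le x^{1-\eta}$ in total. We are left with the sum of $|\Phi_1\mat msdn|$, where $\lambda_2$ is supported at $1$, over $\lap x$ matrices of determinant $a$.

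As before, we may assume that $J\preceq L$ and pass to admissible matrices. We have $B\approx H\approx1$, $U_1\asymp M$, $U_2\asymp S'$ and $X\approx x$. Moreover
\[
X_1X_2\preceq\frac{L^2S'}{N}\Big(\frac M{S'}+L^2+\frac{L^2S'}{M}\Big)\ll L^4\Big(\frac MN+\frac NM\Big)\le x^{1-\eps}.
\]
Cauchy--Schwarz and Theorem \ref{thm:LS} bound the sum by $x^{1-\eps/6+O(\eta)}$.
\end{proof}

\section{Factorization of well-factorable weights}\label{sec:fact}

The different factorizations of a well-factorable weight have a common refinement. Its factors need not be bounded, but the next lemma shows that they can be replaced by bounded ones.

\begin{lemma}\label{lem:UFD}
Let $\lambda\ne0$ be well-factorable of level $Q\le x$. There are numbers $P_1,\dots,P_k\ge1$ with the following properties, where $P_I=\prod_{i\in I}P_i$.
\begin{itemize}
\item[(a)] For each $Q'\in[1,Q]$ there is a set $I$ with $P_I\le Q'$ and $P_{I^c}\le Q/Q'$.
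\item[(b)] Let $I_1,I_2,I_3$ partition the indices, and let $\delta>0$ be small and fixed. Then $\lambda=\lambda'+\lambda''$, where $\sum_q|\lambda''_q|/q\ll x^{-\delta^2/3}$ and $\lambda'$ is a linear combination of convolutions of three $1$-bounded sequences of levels $x^\delta P_{I_1}$, $P_{I_2}$, $P_{I_3}$. The absolute values of the coefficients have sum at most $x^{14\delta}$.
\end{itemize}
\end{lemma}

\begin{proof}
Finitely supported sequences form, under convolution, a polynomial ring over $\mathbb C$ with one variable for each prime. Factor $\lambda$ into irreducibles, and let $P_i$ be the largest element in the support of the $i$th factor. Largest elements of supports multiply under convolution, so (a) follows from unique factorization.

For (b), group the factors as $\lambda=\pi_1*\pi_2*\pi_3$. Let $w=(\log x)^{1/\delta}$. In this proof $d$ has only prime factors $\le w$, and $n$ has only prime factors $>w$. Rankin's trick gives
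\[
\sum_{d>x^\delta}\frac1d\le x^{-\delta^2/2}\prod_{p\le w}(1-p^{-1+\delta/2})^{-1}\lap x^{-\delta^2/2}.
\]
So the terms $\lambda_{dn}$ with $d>x^\delta$ may be put in $\lambda''$.

Let $\chi$ be completely multiplicative, with the values $\chi(p)$, $p\le w$, chosen independently and uniformly among the roots of unity of some fixed order exceeding $\log_2x$. Put $\pi^\chi(n)=\sum_d\pi(dn)\chi(d)/d$. The map $\pi\mapsto\pi^\chi$ respects convolution and does not increase levels. Moreover
\begin{equation}\label{eq:chi}
\lambda_{dn}=d\,\mathbb E_\chi\,\overline{\chi(d)}\,(\pi_1^\chi*\pi_2^\chi*\pi_3^\chi)(n)\qquad(d\le x^\delta).
\end{equation}

Bombieri's inequality \cite{BBEM} states that the norm $(\sum_\alpha\alpha!\,|a_\alpha|^2)^{1/2}$ on homogeneous polynomials $\sum a_\alpha z^\alpha$ is supermultiplicative. The polynomial attached to $\lambda^\chi$ has degree $m\le\log x/\log w$, so $m!\le x^\delta$. Put $\|\pi\|^2=\sum_n|\pi(n)|^2/n$. Rescaling the variables and homogenizing, we obtain
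\[
\prod_{j\le3}\|\pi_j^\chi\|^2\le m!\,\|\lambda^\chi\|^2\ll x^\delta(\log x)^3.
\]
For each $\chi$ we may thus rescale the three factors, keeping their convolution fixed, so that $\|\pi_j^\chi\|^2\le x^\delta$.

Then $\sum|\pi_j^\chi(n)|/n\lap x^{\delta/2}$, and the terms with $|\pi_j^\chi(n)|>x^{4\delta}$ contribute at most $x^{-3\delta}$ to this sum. Deleting them in \eqref{eq:chi} adds $\lap x^{-\delta}$ to $\sum|\lambda''_q|/q$. Finally, attach $d$ to the first factor and divide each factor by $x^{4\delta}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ranges}]
Let $\vartheta=\frac{25}{43}$ in part (a). In part (b) let $\vartheta=\frac{39}{67}$, $R=1$ and $\gamma_1=1$. We measure all levels as powers of $z=x^{1-\eps}$. Thus $R=z^\varrho$ with $\varrho\le\frac13$, and $\lambda$ is well-factorable of level $z^{\vartheta-\varrho}$. Write $P_i=z^{p_i}$ and $p_I=\sum_{i\in I}p_i$.

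Let $\frac17\le\nu\le\frac12$. Denote by $q_1,s_i,l_i,t,l$ the exponents of $Q_1,S_i,L_i,T,L$ to the base $z$. Suppose that grouping the $P_i$ into three sets, and attaching $\gamma$ to the first, gives levels with $q_1\le\nu$ and one of
\begin{align*}
&2\nu+2t-l\le1,\qquad2\nu+2t+3l\le2,\qquad\nu\le0.45;\tag{A$'$}\\
&s_1=0,\qquad\nu+q_1+s_2\le1,\qquad2q_1+3s_2+4l\le2.\tag{B$'$}
\end{align*}
Then $\nu$ is good. Indeed, apply Lemma \ref{lem:UFD}(b) with $\delta=\eta/100$. Each term of $\gamma*\lambda'$ satisfies the hypotheses of Proposition \ref{prop:II} with $\eps/10$, so $\gamma*\lambda'$ contributes $\lap x^{1-\eta/2+14\delta}$. For $\omega''=\gamma*\lambda''$, the bound $|c_k(n)|\le(k,n)$ gives
\[
\sum_{1\le n\ll x}|Y^\flat_{\omega''}(n)|\lap x\sum_q\frac{|\omega''_q|}{q}\lap x^{1-\delta^2/3}.
\]

Put $h=2\vartheta-1$ and $b=(1-\vartheta)/3$, so that $b<h<\frac65b$ and $\vartheta-b<0.45$. When $t=\vartheta-\nu>b$, condition (A$'$) says that $h\le l\le2b$.

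\medskip\noindent\emph{Claim. Let $\varrho\le\nu\le\frac12$ and $t=\vartheta-\nu\le2b$. Then $\nu$ is good, unless $b<p_i\le t<6(h-b)$ for some $i$.}\medskip

By Lemma \ref{lem:UFD}(a), choose $I$ with $p_I\le t$ and $p_{I^c}\le\nu-\varrho$. If $t\ge h$, use (A$'$) with $(l_1,l_2)=(t,0)$. If $t\le b$, use (B$'$) with $q_1=\nu$ and $l_1=l_2=t$, noting that $2\nu+8t=2\vartheta+6t\le2$. So assume $b<t<h$.

Suppose first that there are $I'\subset I$ and $u\in[h-t,b]$ with
\begin{equation}\label{eq:split}
p_{I'}\le u,\qquad p_{I\setminus I'}\le t-u.
\end{equation}
If $t+u\le2b$, then (A$'$) holds with $(l_1,l_2)=(t,u)$. Otherwise $u>2b-h>h/2$, and it holds with $(l_1,l_2)=(u,u)$.

Such $I'$ and $u$ exist if $p_i\le b$ for all $i\in I$. If $p_I\le b$, take $I'=I$ and $u=b$. Otherwise take a single index with $p_i\ge h-t$ or, if there is none, add indices until their sum first reaches $h-t$. Then put $u=p_{I'}$.

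So we may assume that $p=p_i\in(b,t]$ for some $i\in I$. If $t-p\ge h-t$, then \eqref{eq:split} holds with $I'=I\setminus\{i\}$ and $u=t-p$. Otherwise we regroup. By Lemma \ref{lem:UFD}(a), choose $I_0$ with $p_{I_0}\le h-t$ and $p_{I_0^c}\le\vartheta-\varrho-(h-t)$. Then $i\notin I_0$, and we may take
\[
s_2=p,\qquad l_2=h-t,\qquad l_1=p+h-t,\qquad q_1=\vartheta-l_1<\nu.
\]
Now $\nu+q_1+s_2=2\vartheta-h=1$, and
\[
2q_1+3s_2+4l=2\vartheta+5p+6(h-t)\le2+6(h-b)-t.
\]
So (B$'$) holds when $t\ge6(h-b)$. This proves the claim.

For $\vartheta=\frac{25}{43}$ we have $6(h-b)=b=\frac6{43}$ and $\vartheta-\frac13<2b$. This gives part (a).

For $\vartheta=\frac{39}{67}$ we measure exponents in units of $\frac1{201}$, so that $\vartheta=117$, $h=33$ and $b=28$. The claim covers $\nu\in[61,87]\cup[89,100.5]$. It covers all of $[61,100.5]$ unless some $p=p_i$ lies in $(28,30)$. Assuming that there is such a $p$, it remains to show that every $\nu\in[30,33]$ is good.

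Choose $I_0$ with $p_{I_0}\le\nu-p$ and $p_{I_0^c}\le117-\nu+p$, and let $I$ be the complement of $I_0\cup\{i\}$. Then $p_{I^c}\le\nu$ and $p_I\le t:=117-\nu$. Next choose $I_1$ with $p_{I_1}\le28$ and $p_{I_1^c}\le89$, and put $I'=I\cap I_1$. Since $i\notin I_1\cup I$,
\[
p_{I\setminus I'}\le89-p<61\le t-23.
\]
Thus \eqref{eq:split} holds with $u=\max(p_{I'},23)\le28$. Taking $l_1=l_2=u$ gives $h\le l\le2b$, as required.
\end{proof}

\section{A spectral large sieve for matrices}

It remains to prove Theorem \ref{thm:LS}. Let $\Gamma=\mathrm{PSL}_2(\Z)$ act on the hyperbolic plane $\mathbb H$. Matrices are taken up to sign. For $1\le Z\le x^{O(1)}$, let $k_Z(z,z')$ be the indicator function of $\dist(z,z')\le\log Z+5$, divided by the area of a disc of that radius. This area is $\asymp Z$. Put $\kappa_Z=k_Z*k_Z$.

\subsection{Kernel estimates}

\begin{lemma}\label{lem:kernel}
\leavevmode
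\begin{itemize}
\item[(a)] If $X=X_0X_1X_2$ with $X_i\ge1$ and $\dist(z,z')\le\log4X$, then
\[
(k_{X_1}*k_{X_0}*k_{X_2})(z,z')\gg1/X.
\]
\item[(b)] We have $\kappa_Z(z,z')\ll Z^{-1}e^{-\dist(z,z')/2}$, and $\kappa_Z$ is supported on $e^{\dist(z,z')}\ll Z^2$.
\item[(c)] For every congruence subgroup $\Gamma'$, convolution with $k_Z$ has norm $O(Z^{-1/3})$ on the functions of mean zero in $L^2(\Gamma'\backslash\mathbb H)$. The implied constant is absolute.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), cut the geodesic from $z$ to $z'$ into three pieces, of lengths at most $\log X_i+1$ for $i=1,0,2$. Then integrate over the unit discs about the two cut points.

For (b), let $o$ be the midpoint of $z$ and $z'$. The identity
\[
\cosh\dist(z,w)+\cosh\dist(z',w)=2\cosh\big(\tfrac12\dist(z,z')\big)\cosh\dist(o,w)
\]
shows that the two discs meet in a set of area $\ll Ze^{-\dist(z,z')/2}$.

For (c), Kim and Sarnak \cite[Appendix 2]{KS} show that the spectrum of the Laplacian on this space lies in $[\frac14-(\frac7{64})^2,\infty)$. The corresponding spherical functions are $\ll(1+r)e^{-25r/64}\ll e^{-r/3}$ at distance $r$. Convolution with $k_Z$ acts on the spectrum by their averages over the disc \cite[Chapter 1]{Iw}.
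\end{proof}

The \emph{height} of $z$ at a primitive vector $w=(w_1,w_2)^T$ is $\operatorname{Im}z/|w_2z-w_1|^2$. It equals $\operatorname{Im}\gamma z$ for any $\gamma\in\Gamma$ with $\gamma w=\pm e_1$, where $e_1,e_2$ is the standard basis.

\begin{lemma}\label{lem:orbit}
\leavevmode
\begin{itemize}
\item[(a)] If all heights of $z$ and $z'$ are at most $V$, then $\sum_{\gamma\in\Gamma}\kappa_Z(z,\gamma z')\lap1+V/Z$.
\item[(b)] Suppose that $z$ and the points of a set $\mathcal Z$ have imaginary parts at most $t$, and that the real parts of the points of $\mathcal Z$ are at least $\delta$ apart. Then $\sum_{z'\in\mathcal Z}\kappa_Z(z,z')\lap(1+t/\delta)/Z$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), move $z,z'$ to the standard fundamental domain. By symmetry we may suppose that their imaginary parts satisfy $1\ll t\le t'\le V$. We count the $\gamma=(\gamma_{ij})$ with $e^{\dist(z,\gamma z')}\le C$, for $C\ge1$.

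There are $O(V\sqrt C)$ of them with $\gamma_{21}=0$. For the others, $|\gamma_{21}|\ll\sqrt{C/(tt')}$. Given $\gamma_{21}$, the entries $\gamma_{22}$ and $\gamma_{11}$ lie in intervals of lengths $O(\sqrt{Ct'/t})$ and $O(\sqrt{Ct/t'})$, and $\gamma_{22}$ determines $\gamma_{11}$ modulo $\gamma_{21}$. The total is $O(C\log2C+V\sqrt C)$. Now sum over dyadic $C\ll Z^2$, using Lemma \ref{lem:kernel}(b).

Part (b) follows from Lemma \ref{lem:kernel}(b) and $e^{\dist(z,z')/2}\gg1+|\operatorname{Re}(z-z')|/t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LS}}
Put $z_1=i/y$, $z_2=iW$ and $X_0=X/(X_1X_2)$. For $g\in\mathcal G$ we have
\[
2\cosh\dist(z_1,gz_2)=\frac1{\det g}\Big(yWu_1^2+\frac{yu_2^2}{W}+\frac{Wv_1^2}{y}+\frac{v_2^2}{yW}\Big)\le4X.
\]
Let $\mathcal K=k_{X_1}*k_{X_0}*k_{X_2}$. By Lemma \ref{lem:kernel}(a) and positivity, the sum in the theorem is $\ll X\Sigma$, where
\[
\Sigma=\sum_{s\le S}\sum_{h\in\mathcal H}\sum_{\gamma\in\Gamma}\mathcal K(z_1,\gamma hz_2)|\Phi_s(\gamma h)|^2.
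\]

Expand the square, and fix $s$ and $\boldsymbol\ell=(\ell_1,\ell_2,\ell_1',\ell_2')$. Let $\Gamma$ act diagonally on
\[
\Omega=\mathbb P^1(\Z/\ell_1)\times\mathbb P^1(\Z/s\ell_2)\times\mathbb P^1(\Z/\ell_1')\times\mathbb P^1(\Z/s\ell_2').
\]
Two primitive vectors agree in $\mathbb P^1(\Z/\ell)$ exactly when $\ell$ divides their determinant. With $p_j=(1,-sj)^T$, define points of $\Omega$ by
\[
\mathbf p_{j,j'}=(p_j,p_j,p_{j'},p_{j'}),\qquad\mathbf w_h=(he_1,he_2,he_1,he_2).
\]
The four divisibility conditions in $|\Phi_s(\gamma h)|^2$ then say that $\gamma\mathbf w_h=\mathbf p_{j,j'}$. On $\Gamma\backslash(\mathbb H\times\Omega)$ define
\begin{align*}
\mathcal P_1(z,\mathbf u)&=\sum_{j,j'}\theta(j)\theta(j')\sum_{\gamma\in\Gamma}k_{X_1}(z,\gamma z_1)\1_{\mathbf u=\gamma\mathbf p_{j,j'}},\\
\mathcal P_2(z,\mathbf u)&=\sum_{h\in\mathcal H}\sum_{\gamma\in\Gamma}k_{X_2}(z,\gamma hz_2)\1_{\mathbf u=\gamma\mathbf w_h}.
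\end{align*}
Unfolding gives
\[
\Sigma=\sum_{s,\boldsymbol\ell}\lambda_1(\ell_1)\lambda_2(\ell_2)\overline{\lambda_1(\ell_1')\lambda_2(\ell_2')}\,\langle k_{X_0}*\mathcal P_2,\mathcal P_1\rangle.
\]

Each $\Gamma$-orbit $\mathcal O\subset\Omega$ gives one component of the quotient, a congruence surface of area $\frac\pi3|\mathcal O|$. So the locally constant functions contribute
\[
\frac3\pi\sum_{h,j,j'}\theta(j)\theta(j')\,\mathbb E_\gamma\1_{\gamma\mathbf w_h=\mathbf p_{j,j'}}
\]
to the inner product. Here $\mathbb E_\gamma$ is the mean over $\mathrm{SL}_2(\Z/\mathfrak q)$, where $\mathfrak q$ is a common multiple of all the moduli. We sum these terms over $\boldsymbol\ell$, and apply Lemma \ref{lem:kernel}(c) and Cauchy--Schwarz to the rest. This gives
\begin{equation}\label{eq:three}
\Sigma\lap\sum_{s,h}\mathbb E_\gamma|\Phi_s(\gamma h)|^2+X_0^{-1/3}\Big(\sum_{s,\boldsymbol\ell}\|\mathcal P_1\|^2\Big)^{1/2}\Big(\sum_{s,\boldsymbol\ell}\|\mathcal P_2\|^2\Big)^{1/2}.
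\end{equation}
The theorem follows once we show that the three sums are $\lap H/J$, $\lap1$ and $\lap H^2$ respectively.

\emph{The first sum.} For admissible $g$, write $\Phi_s(g)=\sum_j\theta(j)G(j)$ as in \eqref{eq:Phi}. The periodic function $G$ vanishes unless $s\mid v_2$. Since the columns are primitive, each pair $(\ell_1,\ell_2)$ confines $j$ to at most one class modulo $[\ell_1/(\ell_1,s),\ell_2]$. Each such modulus arises from $\lap1$ pairs. Hence the Fourier coefficient of $G$ at a reduced fraction $c/k$ is $\lap\1_{s\mid v_2}/k$, and it vanishes for $k>L$.

The Fourier transform of $\theta$ vanishes at $0$ and is $\ll\min(1,(J\|\alpha\|)^{-1})$ at $\alpha$. So $\sum_{c\bmod k}|\widehat\theta(c/k)|^2\ll k/J$. Left multiplication of $\gamma$ by $\mat10s1$ translates $G$ and preserves $\mathbb E_\gamma$. Parseval's identity now gives
\[
\mathbb E_\gamma|\Phi_s(\gamma h)|^2\lap\mathbb E_\gamma\1_{s\mid v_2}\sum_{k\le L}\frac1{kJ}\lap\frac1{sJ}.
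\]
Thus the first sum is $\lap H/J$.

\emph{The second sum.} By unfolding,
\[
\|\mathcal P_1\|^2\le\sum_{i,i',j,j'}|\theta(i)\theta(i')\theta(j)\theta(j')|\sum_\gamma\kappa_{X_1}(z_1,\gamma z_1)\1_{\gamma\mathbf p_{j,j'}=\mathbf p_{i,i'}}.
\]
Put $\Delta=\det(\gamma p_j,p_i)$ and $\Delta'=\det(\gamma p_{j'},p_{i'})$, which are $\ll x^{O(1)}$. A contributing term has $\ell_1,s\ell_2\mid\Delta$ and $\ell_1',s\ell_2'\mid\Delta'$, and in particular $s\mid\gamma_{21}$. The number of possible $\boldsymbol\ell$ is therefore
\[
\lap\1_{s\mid\gamma_{21}}(1+L\1_{\Delta=0})(1+L\1_{\Delta'=0}).
\]

All heights of $z_1$ are at most $y$, and its height at each $p_j$, including $p_0=e_1$, is at most $1$. Moving $p_i$ and $p_j$ to $e_1$ and using Lemma \ref{lem:orbit}(b), we get
\begin{equation}\label{eq:cusp}
\sum_{\gamma p_j=\pm p_i}\kappa_{X_1}(z_1,\gamma z_1)\lap1/X_1.
\end{equation}

Recall that $\sum|\theta|\le2$ and $|\theta|\le1/J$. Consider first the term $\1_{s\mid\gamma_{21}}$ alone. There are $\lap1$ choices of $s$ if $\gamma_{21}\ne0$, and at most $S$ otherwise. By Lemma \ref{lem:orbit}(a) and \eqref{eq:cusp}, this term contributes $\lap1+(y+S)/X_1$. By \eqref{eq:cusp}, the terms with one factor $L$ contribute $\lap SL/X_1$. In the term with $L^2$, the index $i'$ is determined by $s,\gamma,j'$, so the contribution is $\lap SL^2/(JX_1)$. By the definition of $X_1$, the second sum is $\lap1$.

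\emph{The third sum.} In the same way, with $\Delta_i=\det(\gamma h'e_i,he_i)$,
\[
\sum_{s,\boldsymbol\ell}\|\mathcal P_2\|^2\lap\sum_{h,h'\in\mathcal H}\sum_\gamma\kappa_{X_2}(hz_2,\gamma h'z_2)(1+L_1^2\1_{\Delta_1=0})(1+SL_2^2\1_{\Delta_2=0}).
\]
For $h=\mat1\rho0b$, the height of $hz_2$ at $w$ is
\[
\frac{bW}{(w_2\rho-w_1b)^2+w_2^2W^2}.
\]
It equals $W/b$ if $w=\pm e_1$ and $1/(bW)$ if $w=\pm(\rho,b)^T$, and it is at most $b$ otherwise. By Lemma \ref{lem:orbit}(a), the term without indicators contributes $\lap H^2(1+(B+W+W^{-1})/X_2)$.

If $\Delta_1=0$, then $\gamma h'=\pm\mat1{\rho'}0{b'}$ with $\rho'\in\Z$, $(\rho',b')=1$ and $b'\sim B$. The points $\gamma h'z_2=(\rho'+iW)/b'$ have imaginary parts at most $W/B$, and their real parts are at least $(2B)^{-2}$ apart. By Lemma \ref{lem:orbit}(b), the term $L_1^2\1_{\Delta_1=0}$ contributes $\lap HL_1^2(1+BW)/X_2$.

Right multiplication by $\mat0{-1}10$ interchanges the columns up to sign and replaces $W$ by $1/W$. So the term $SL_2^2\1_{\Delta_2=0}$ contributes $\lap HSL_2^2(1+B/W)/X_2$. Finally, $\Delta_1=\Delta_2=0$ forces $\gamma h'=\pm h$, and these terms contribute $\lap HSL^2/X_2$.

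By the definition of $X_2$, the third sum is $\lap H^2$. In view of \eqref{eq:three}, this proves Theorem \ref{thm:LS}. \qed

\end{document}
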